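\documentclass[10pt,conference]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\fp}{\mathtt{fp}}
\newcommand{\occ}{\mathrm{occ}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title{Optimal Deterministic Document Exchange\\ \large and Order-Optimal Codes for Insertions and Deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time document exchange protocol whose communication is optimal up to a constant factor. For all $n$ and $k\le n/2$ it maps an arbitrary $n$-bit file $F$ to a summary of $O(k\log\frac nk)$ bits. From this summary and any file $F'$ within edit distance $k$ of $F$ one can efficiently compute $F$.

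This settles the deterministic case of a question of Orlitsky (FOCS'91). Haeupler (FOCS'19) reached the same size with a randomized scheme. The best deterministic bound with running time polynomial in both $n$ and $k$ was $O(k\log^2\frac nk)$, due to Haeupler and to Cheng, Jin, Li and Wu (FOCS'18).

As a consequence we obtain efficient systematic binary codes that correct $k$ adversarial insertions, deletions and substitutions with order-optimal redundancy $O(k\log\frac nk)$. For a $\delta$ fraction of errors their rate is $1-O(\delta\log\frac1\delta)$, improving on $1-O(\delta\log^2\frac1\delta)$.
\end{abstract}

\section{Introduction}

This paper shows that efficient document exchange with summaries of optimal size does not need randomness. It also gives efficient binary codes for insertions and deletions whose redundancy is within a constant factor of optimal for every number of errors.

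In the document exchange problem a sender holds an $n$-bit file $F$ and a receiver holds a version $F'$ with edit distance\footnote{$ED(F,F')$ is the least number of insertions, deletions and substitutions turning $F$ into $F'$. Logarithms are to base two.} $ED(F,F')\le k$. The sender knows $k$ but not $F'$. It transmits one message, the summary, from which the receiver must reconstruct $F$. The problem models the synchronization of replicated data over a slow link.

All strings of Hamming weight $k$ are within distance $k$ of $0^n$, so a summary needs at least $\log\binom nk\ge k\log\frac nk$ bits. Orlitsky~\cite{orlitsky} showed that this order can be attained in exponential time and asked for an efficient protocol.

Irmak, Mihaylov and Suel~\cite{ims} gave an efficient randomized protocol with $O(k\log\frac nk\log n)$ bits. Further randomized schemes followed~\cite{jowhari,cgk,bz}, until Haeupler~\cite{haeupler} reached $O(k\log\frac nk)$. His protocol can err, and it requires $F'$ to be independent of the sender's random bits.

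On the deterministic side, Belazzougui~\cite{belazzougui} obtained $O(k^2+k\log^2n)$ bits. Haeupler~\cite{haeupler} and, independently, Cheng, Jin, Li and Wu~\cite{cjlw} improved this to $O(k\log^2\frac nk)$. Whether the extra logarithmic factor can be removed is the closing question of~\cite{haeupler}. Summaries of $O(k\log n)$ bits were known for constant $k$, with running time $n^{O(k)}$~\cite{sgb}, and for uniformly random files~\cite{cjlw}.

Deterministic protocols yield systematic error correcting codes. For a $\delta$ fraction of errors the two protocols above give rate $1-O(\delta\log^2\frac1\delta)$, which to our knowledge is the best rate known for efficient binary codes. Cheng et al.\ also gave non-systematic codes with redundancy $O(k\log n)$, which is order optimal for $k\le n^{1-\epsilon}$. Recent work has concentrated on the leading constant for fixed $k$. Gabrys, Singhvi and Yaakobi~\cite{gsy} achieve redundancy $2k\log n+O_k(1)$, and En Gad~\cite{engad} achieves $(2k-1)\log n+O_k(\log\log n)$ for $k\ge2$. These codes are not systematic, and their running time is polynomial only for fixed $k$.

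\section{Our Results}

Our main result answers the questions of Orlitsky and Haeupler for the whole range of $k$.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm which, given $F\in\{0,1\}^n$ and $1\le k\le n/2$, computes a summary $S_F$ of $O(k\log\frac nk)$ bits. There is a deterministic recovery algorithm which, given $S_F$ and any $F'$ with $ED(F,F')\le k$, outputs $F$. Both run in time $n^{O(1)}$, with an exponent that does not depend on $k$.
\end{theorem}

For $k>n/2$ it is order optimal to send $F$ itself. Theorem~\ref{thm:main} strengthens both the randomized and the deterministic theorem of~\cite{haeupler}. It has the following consequence for codes.

\begin{theorem}\label{thm:codes}
For all $n$ and $1\le k\le n/2$ there is a systematic binary code with $n$ message bits and $O(k\log\frac nk)$ redundant bits that corrects any $k$ edits. Encoding and decoding are deterministic and take time $n^{O(1)}$. In particular, for every sufficiently small $\delta>0$ there are efficient binary codes of rate $1-O(\delta\log\frac1\delta)$ that correct a $\delta$ fraction of edits.
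\end{theorem}

By the Hamming bound this redundancy is order optimal even for substitutions alone. The hidden constants and the exponent of the running time are large. We do not improve the leading constants known for fixed $k$.

\section{Words and Summary Structure}

Section~\ref{sec:intuition} explains the summary informally. Sections~\ref{sec:notation} and~\ref{sec:hamming} fix notation and the tools for Hamming errors. Sections~\ref{sec:cuts} to~\ref{sec:recipes} construct the family of substrings on which the summary is based.

\subsection{Intuition for the Summary Structure}\label{sec:intuition}

The protocols of~\cite{ims,haeupler,cjlw} locate the edits by repeated halving. In each of $\log\frac nk$ levels they correct $O(k)$ wrong hashes with an error correcting code. Against worst-case errors one such correction already costs $k\log\frac nk$ bits, so we can afford only a constant number of them.

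For random files Cheng et al.~\cite{cjlw} avoid the levels. Short substrings of a random file are unique, so the file can be stored as a linked list of them. In a general file, the length at which substrings become rare varies from place to place. We use this threshold length from both sides. Substrings just above it are rare enough to serve as \emph{anchors} in a linked list. Substrings below it are frequent, so the receiver can learn them as a \emph{dictionary}, and the text between anchors consists of few dictionary fragments.

The main difficulty is to agree on the dictionary. One edit changes the counts of substrings of all lengths, and may push one across the threshold at every length. We therefore select a family of substrings, called \emph{words}, in which the words through any point form $O(1)$ nested chains. Along a chain the counts decrease, while we let the thresholds increase. Each edit then moves only $O(1)$ words across their thresholds.

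Once the anchors are known, each edit is confined to polylogarithmically many dictionary fragments. A constant number of levels with large branching finishes the recovery. Finally, when $k$ is nearly linear we cannot afford names of $\log n$ bits. We then work in blocks of length $(n/k)^{O(1)}$, and Section~\ref{sec:align} shows how the receiver locates these blocks in $F'$.

\subsection{String Notation and Parameters}\label{sec:notation}

The \emph{positions} of a string $S$ are $0,\dots,|S|$. They lie between the letters, and $S[p,q)$ is the substring between positions $p$ and $q$. For an interval $I$ we write $S[I]$ for its content and $I+d$ for its translate. \emph{Efficient} means deterministic time $n^{O(1)}$.

Let $m=\lceil n/k\rceil$. If $m$ is smaller than an absolute constant, chosen after all other constants, the summary is $F$. So we assume that $m$ is large. Let $L$ be the smallest power of four with $L\ge\log m$, and let $g=\sqrt L$. Our budget is $O(kL)$ bits. Since $\log n=O(kL)$, the summary can include $n$ and $k$.

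Let $a$ be the absolute constant fixed in Section~\ref{sec:align}. We distinguish two cases.
\begin{itemize}
\item If $n\le m^{1000a}$, let $M$ be the smallest power of two with $M\ge n$, and let $u=1$.
\item Otherwise let $M=2^{aL}$ and $u=\lceil\log n/\log M\rceil$.
\end{itemize}
Append equally many zeros to $F$ and $F'$ to make $|F|$ a multiple of $uM$. This at most doubles the length, which we keep calling $n$, so $n\le2km$. Cut $F$ into $N=n/M$ \emph{blocks} $X_1,\dots,X_N$. In both cases $\log M=O(L)$, $N=O(k)$, and $2L$ divides $M$. In the first case $N=1$.

We say that the receiver \emph{can learn} an object if the following holds. The sender can efficiently compute $O(kL)$ bits from $F$ alone, and from these bits, $F'$ and what it has learned before, the receiver can efficiently compute the object. The summary is the concatenation of $O(1)$ such messages.

\subsection{Fingerprints and Syndromes}\label{sec:hamming}

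The fingerprint $\fp(S)$ is the integer with binary expansion $1S$, reduced modulo a prime. A nonzero $t$-bit integer has at most $t$ prime divisors. Hence any $s$ strings of length at most $t$ are separated by some prime of size $(st)^{O(1)}$.

For every block the sender transmits an $O(L)$-bit prime that separates all substrings of that block. Whenever we discuss a block, $\fp$ uses its prime. Strings that do not occur in the block may collide.

As in~\cite{haeupler,cjlw} we correct Hamming errors with algebraic geometry codes.

\begin{lemma}\label{lem:hamming}
Consider a vector of at most $k2^{O(L)}$ entries, each of $O(L)$ bits, that is efficiently computable from $F$. If the receiver has a guess that is wrong in $O(k)$ entries, it can learn the vector.
\end{lemma}
\begin{proof}
Let $t=O(k)$ be a power of two bounding the number of errors. Choose a power of two $\ell=2^{O(L)}$, $\ell\ge16$, such that entries fit into $\F_{\ell^2}$ and the length is at most $(\ell-1)t$. If $t\le\ell$, send $2t$ Reed--Solomon syndromes.

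Otherwise let $\ell^{e-1}<t\le\ell^e$. The $e$-th field of the Garcia--Stichtenoth tower over $\F_{\ell^2}$~\cite{gs} has genus at most $\ell^e$. It has $(\ell-1)\ell^e$ rational places lying over completely split places, and one totally ramified place at infinity. Its one-point codes can be constructed in time polynomial in their length~\cite{shum}.

The last step of the tower is Galois with group $\F_2^{\log\ell}$. Take the fixed field of a subgroup of order $\ell^e/t$. It has $(\ell-1)t$ evaluation places and, by the Hurwitz formula, genus at most $t+1$. Its one-point codes consist of those codewords of the larger field that are constant on orbits, so they can be computed by linear algebra.

Send the syndrome with respect to the functions of pole order at most $5t+3$. It has $O(t)$ symbols. The receiver subtracts the syndrome of its guess. In genus $\gamma$, the algorithm of~\cite{sv} finds $t$ errors from the syndrome once the pole order is at least $2t+3\gamma-1$, which holds here.
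\end{proof}

\subsection{Locally Consistent Cuts}\label{sec:cuts}

The next lemma is a variant of standard locally consistent parsing. It combines deterministic coin tossing~\cite{cv,msu} with the idea of merging only short phrases~\cite{krrw}. A \emph{tile} is the interval between two consecutive cuts.

\begin{lemma}\label{lem:cuts}
There are an absolute constant $c$ and a polynomial-time algorithm with the following property. To every string $S$ over an alphabet of size $\sigma\ge2$ it assigns sets of cuts $\C_1\supseteq\C_2\supseteq\C_4\supseteq\cdots$, all containing $0$ and $|S|$, where $\C_1$ contains every position. For every power of two $b$:
\begin{enumerate}
\item[(a)] Whether $p\in\C_b$ depends only on $S[p-cb,p+cb)$, with blanks read outside $S$.
\item[(b)] Every closed interval of length $b$ contains at most $c$ cuts of $\C_b$.
\item[(c)] Every tile of $\C_b$ has length at most $Gb$ or has a period at most $b$, where $2\le G=O(\log(\sigma|S|))$.
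\end{enumerate}
\end{lemma}
\begin{proof}
Start with all positions and delete cuts in rounds. The set $\C_b$ is what remains after round $3\log b$. In round $t$ let $\beta=2^{t/3}$, and let $T_1,T_2,\dots$ be the current tiles. A tile is \emph{short} if its length is at most $\beta$. It is \emph{free} if it is short and its content differs from that of each neighbor.

Encode contents injectively as integers. For integers $x\ne y$ let $\chi(x,y)=2s+y_s$, where $s$ is the lowest bit position in which they differ and $y_s$ is that bit of $y$. If $x\ne y\ne z$ then $\chi(x,y)\ne\chi(y,z)$. When $T_{i-2},T_{i-1},T_i$ are free, give $T_i$ the color $\chi(\chi(T_{i-2},T_{i-1}),\chi(T_{i-1},T_i))$. Adjacent colors differ, and all colors are $O(\log(\sigma|S|))$.

Simultaneously delete
\begin{itemize}
\item every cut between two equal short tiles, and
\item every cut between free tiles $T_{i-1},T_i$, unless $T_{i-1},T_i,T_{i+1}$ are all colored and $T_i$ has the largest of the three colors.
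\end{itemize}

The fate of a cut is determined by the letters and cuts within distance $5\beta$. Summing over the rounds gives (a).

A newly formed tile is either a power of a short tile or a concatenation of free tiles. In the second case its colors have no interior local maximum, so it has $O(\log(\sigma|S|))$ constituents. This gives (c).

For (b), consider five consecutive short tiles. Either two adjacent ones are equal, or the middle three are free. In both cases one of the four inner cuts is deleted. An interval $I$ meets at most $|I|/\beta+2$ tiles that are not short. So the number $n_t$ of cuts in $I$ after round $t$ satisfies $n_t\le\frac34n_{t-1}+O(|I|/\beta+1)$. Since $\frac34\cdot2^{1/3}<1$, induction gives $n_t=O(|I|/\beta+1)$.
\end{proof}

\subsection{Words}\label{sec:words}

Words are defined for binary strings. Let $r=c+1$ and fix a power of two $\Gamma\ge20c$. The \emph{scales} are $1,\Gamma,\Gamma^2,\dots$. A word will be a tile together with margins, and the margins are adjusted so that words of different scales do not end close to each other.

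A real number $x$ is \emph{left-clear} for scale $b$ if, for every scale $b'<b$, the point $x+rb'$ is at distance at least $2b'/\Gamma$ from $\C_{b'}$. \emph{Right-clear} is defined in the same way with $x-rb'$.

Every closed interval of length $b/\Gamma$ contains a point that is left-clear for $b$. This is vacuous for $b=1$. For $b=\Gamma b'$, Lemma~\ref{lem:cuts}(b) shows that scale $b'$ excludes at most $2c$ open intervals of length $4b'/\Gamma$ from the given interval of length $b'$. One of the at most $2c+1$ remaining components has length at least $b'/\Gamma$, and we continue in it by induction. The same holds for right-clear points.

\begin{definition}
Let $[p,q)$ be a tile of $\C_b$ for a scale $b$. Let $x$ be the largest left-clear point with $x\le p-rb$, and let $y$ be the smallest right-clear point with $y\ge q+rb$. If $0\le x$ and $y\le|S|$, then $[\lfloor x\rfloor,\lceil y\rceil)$ is a \emph{word occurrence} of scale $b$, and its content is a \emph{word}.
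\end{definition}

By the observation above, $x$ is within $b/\Gamma$ of $p-rb$ and $y$ is within $b/\Gamma$ of $q+rb$. So both margins of a word have length between $rb$ and $(r+2)b$.

\begin{lemma}\label{lem:intrinsic}
Every occurrence of a word of scale $b$, in any string, is a word occurrence of scale $b$. If a word of scale $b$ is a substring of a word of scale $b'$, then $b\le b'$. In particular the scale of a word is unique.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:cuts}(a), the letters of the word determine that $[p,q)$ is a tile. Whether a point $x'\in[x,p-rb]$ is left-clear depends only on the letters in $[x',x'+2rb/\Gamma]$, which lies inside the word. The right end is symmetric. This proves the first claim.

For the second, suppose $b>b'$. The cut $p\in\C_b\subseteq\C_{b'}$ of the inner word is at distance at least $rb>(r+2)b'$ from both ends of the outer word. It therefore lies strictly inside the tile of the outer word, which is impossible.
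\end{proof}

The following property is the reason for the definition.

\begin{lemma}\label{lem:chain}
Consider a family of word occurrences whose closed intervals share a point. If no member contains a member of smaller scale, then the family has size $O(1)$.
\end{lemma}
\begin{proof}
The tile of a member of scale $b$ comes within $(r+2)b$ of the common point. By Lemma~\ref{lem:cuts}(b) there are $O(1)$ members of each scale. It remains to show that fewer than $17$ scales appear.

Otherwise take $17$ members of distinct scales. None contains another, so their left ends and their right ends are in the same strict order. By the Erd\H{o}s--Szekeres theorem, five of them have monotone scales in this order. By left-right symmetry assume $x_1<\dots<x_5$ and $b_1<\dots<b_5$, and let the tiles be $[p_i,q_i)$.

We have $p_2\ge x_2+rb_2>x_1+(r+1)b_1\ge p_1$. Since $p_2\in\C_{b_1}$, this forces $p_2\ge q_1$. The first and the fifth occurrence intersect, so
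\[
x_5<q_1+(r+3)b_1\le p_2+b_2\le x_2+(r+2)b_2 .
\]
Hence $x_5-x_4<(r+2)b_2<b_4/\Gamma$. The point $x_4+rb_4$ is within $b_4/\Gamma$ of $p_4\in\C_{b_4}$. So $x_5+rb_4$ is at distance less than $2b_4/\Gamma$ from $\C_{b_4}$. This contradicts that $x_5$ is left-clear for $b_5$.
\end{proof}

\subsection{Recipes}\label{sec:recipes}

A \emph{recipe} over a set of words is a program with $O(1)$ instructions. Each instruction does one of the following:
\begin{itemize}
\item it writes down at most $2L$ letters,
\item it names a word of the set by its fingerprint,
\item it concatenates two earlier results, or
\item it takes a substring, with offset and length at most $M$, of the infinite repetition of an earlier result.
\end{itemize}
A recipe has $O(L)$ bits. An occurrence is \emph{strictly inside} a string if it touches neither end.

\begin{lemma}\label{lem:recipes}
For every $z\le M$ there is a \emph{standard partition} of $[0,z)$ into $O(L^2)$ intervals with the following property. For every binary string $Z$ of length $z$ and every part $I$, one can efficiently compute a recipe for $Z[I]$ over the words occurring strictly inside $Z$.
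\end{lemma}
\begin{proof}
Let $G=O(L)$ be the bound of Lemma~\ref{lem:cuts} for length $M$, and let $A=(G+r+4)\Gamma$. The parts are the maximal dyadic intervals $I$ that either have length one or are at distance at least $A|I|$ from both $0$ and $z$. By maximality, a part of length $\ell$ lies within $O(A\ell)$ of an end. So there are $O(A)$ parts of each length, and $O(L^2)$ in total.

Let $I$ be a part with $|I|>1$ and let $b$ be the smallest scale with $b\ge|I|$. By the choice of $A$, consider any tile of scale at most $b$ and length at most $Gb$ that comes within $b$ of $I$. Its word lies strictly inside $Z$.

The part $I$ meets $O(1)$ tiles $T$ of $\C_b$, so it suffices to describe each $I\cap T$. If $|T|\le Gb$, it is a substring of the word of $T$. Otherwise the least period $\pi$ of $T$ is at most $b$. The case $\pi=1$ is immediate.

For $\pi>1$, choose a subinterval $V$ of $T$ of length $\pi$ that meets $I$, and let $b'$ be the largest scale below $\pi$. Then $V$ meets $O(1)$ tiles $T'$ of $\C_{b'}$, all contained in $T$. Suppose one of them has $|T'|>Gb\ge2\pi$. Then $T'$ has a period $\pi'\le b'<\pi$, and by the Fine--Wilf theorem~\cite{fw} it has period $\gcd(\pi,\pi')$. The same would follow for $T$, contradicting the choice of $\pi$.

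So $Z[V]$ is a concatenation of $O(1)$ substrings of words strictly inside $Z$, and $Z[I\cap T]$ is a substring of its repetition.
\end{proof}

\section{Recovery Algorithm}

Algorithm~\ref{alg:recovery} outlines the recovery. Its first steps rely on a general statement about features, which we give in Section~\ref{sec:features}. Sections~\ref{sec:dictionary} to~\ref{sec:splitting} treat the individual steps, and Section~\ref{sec:proof} combines them.

\begin{algorithm}[htb]
\caption{Recovery with Summary Size $O(k\log\frac nk)$}\label{alg:recovery}
\begin{algorithmic}[1]
\State learn the frequent words of every block
\State learn the successor lists of the anchors, and read off the partition of $F$ into segments
\State compute a guess $\hat F$ that is wrong on $O(k)$ segments
\For{$t=1$ to $5$}
\State refine the partition by a factor $g$, and update $\hat F$ so that it is wrong on $O(k)$ of the new parts
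\EndFor
\State learn a recipe for every part and output $F$
\end{algorithmic}
\end{algorithm}

\subsection{Feature Maps}\label{sec:features}

A \emph{feature map} $\Phi$ assigns a finite set of strings to every binary string, such that
\[
|\Phi(S)\sd\Phi(S')|\le\lambda\cdot ED(S,S')
\]
for a constant $\lambda\ge1$. It suffices to check this for a single edit. A feature map may depend on anything the receiver has learned about $F$ so far, and both parties must be able to evaluate it efficiently.

\begin{lemma}\label{lem:align}
Let $\Phi_1,\dots,\Phi_N$ be feature maps. With $O(kL)$ bits from the sender, the receiver can efficiently compute strings $Y_1,\dots,Y_N$ with
\[
\textstyle\sum_j|\Phi_j(X_j)\sd\Phi_j(Y_j)|=O(k).
\]
If all elements of the sets $\Phi_j(X_j)$ have $O(L)$ bits, the receiver can learn these sets.
\end{lemma}

For $N=1$ the first claim holds with $Y_1=F'$. The case $N>1$ is proved in Section~\ref{sec:align}. The second claim follows from the first: apply Lemma~\ref{lem:hamming} to the indicator vector of the pairs $(j,f)$ with $f\in\Phi_j(X_j)$.

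In the next two subsections we describe what happens for one block $X$. Lemma~\ref{lem:align} is always applied to all blocks at once.

\subsection{Learning the Frequent Words}\label{sec:dictionary}

Let $W=\Theta(L^2)$ bound the number of parts in Lemma~\ref{lem:recipes}. For a word $P$ of length at most $M$, let $\mathrm{def}(P)$ be the sequence of recipes which that lemma provides for $Z=P$, padded to exactly $W$ entries. Let $\occ_S(P)$ be the number of occurrences of $P$ in $S$.

\begin{definition}
A word $P$ of scale $\Gamma^s$ is \emph{frequent} if $\occ_X(P)\ge(2s+1)W$. The set of frequent words is the \emph{dictionary} $\D$ of the block $X$.
\end{definition}

By Lemma~\ref{lem:intrinsic}, every word contained in a frequent word is frequent. A word that is not frequent occurs $O(L^3)$ times in $X$.

\begin{lemma}\label{lem:dictionary}
The receiver can learn the dictionaries of all blocks.
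\end{lemma}
\begin{proof}
We reveal the definition of a word gradually as its count approaches the threshold. Let $\Phi(S)$ consist of the triples $(\fp(P),t,\mathrm{def}(P)_t)$, where $P$ is a word of length at most $M$, its scale is $\Gamma^s$, and
\[
1\le t\le\min\{W,\ \occ_S(P)-2sW\}.
\]

We show that $\Phi$ is a feature map. Two strings that differ by one edit have the form $S_1\alpha S_2$ and $S_1\alpha'S_2$ with $|\alpha|,|\alpha'|\le1$. Let $\Phi_0$ be the set defined as above from the counts $\occ_{S_1}+\occ_{S_2}$. By symmetry it suffices to show $|\Phi(S)\sd\Phi_0|=O(1)$ for $S=S_1\alpha S_2$.

Every occurrence in $S$ that lies neither in $S_1$ nor in $S_2$ touches position $|S_1|$. By Lemmas~\ref{lem:intrinsic} and~\ref{lem:chain}, each word has $O(1)$ such occurrences, and in particular at most $W$. So each word contributes $O(1)$ triples to the difference.

Call a word \emph{critical} if it contributes at all. A critical word $P$ of scale $\Gamma^s$ satisfies
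\[
2sW<\occ_S(P)<(2s+2)W.
\]
A word occurs at most as often as each of its substrings. Hence no critical word contains a critical word of smaller scale. Each critical word has an occurrence touching position $|S_1|$, so by Lemma~\ref{lem:chain} there are $O(1)$ critical words.

By Lemma~\ref{lem:align} the receiver can learn $\Phi(X)$. The fingerprints that appear with $t=W$ are exactly those of the frequent words, and their definitions are complete. These definitions name only shorter frequent words, and $\fp$ is injective on substrings of $X$. So the receiver can expand them recursively.
\end{proof}

\subsection{Anchors and Successor Lists}\label{sec:anchors}

Fix the dictionary $\D$ of $X$. An \emph{anchor} in a string $S$ is an occurrence of a word outside $\D$ that contains no other occurrence of a word outside $\D$. By Lemma~\ref{lem:intrinsic}, being an anchor depends only on the content.

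No anchor contains another, so the anchors have distinct starting positions $a_1<\dots<a_t$. With $a_0=0$ and $a_{t+1}=|S|$, the strings $S[a_i,a_{i+1})$ are the \emph{segments} of $S$. Every word occurring strictly inside a segment belongs to $\D$, since otherwise an anchor would start strictly inside that segment.

The \emph{name} of an anchor is its fingerprint. Indices $0$ and $t+1$ get the special names \texttt{start} and \texttt{end}. For $0\le i\le t$, the $i$-th \emph{record} has the name of index $i$ as its key. Its entry consists of the name of index $i+1$, and the length and fingerprint of $S[a_i,a_{i+1})$. The \emph{successor list} of a key is the sequence of entries with that key, in order.

This is the classical encoding of an Eulerian trail by the order of exits at each vertex~\cite{best}. One recovers the sequence of records by beginning at \texttt{start} and always reading the next unread entry of the current key.

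Write $S=S_1\alpha S_2$ as before. The anchors within $S_1$ form a prefix of the sequence of anchors, and those within $S_2$ form a suffix. By Lemma~\ref{lem:chain} there are $O(1)$ others. So one edit replaces $O(1)$ consecutive records and segments, and it causes $O(1)$ edits to the successor lists in total. In $X$ itself every list has length $O(L^3)$, because anchors are not frequent.

\begin{lemma}\label{lem:lists}
The receiver can learn the successor lists of all blocks, and hence the positions and fingerprints of all segments.
\end{lemma}
\begin{proof}
We maintain a map from strings to families of lists with two properties. First, one edit causes $O(1)$ list edits in total. Second, for the string $X$, keys and entries have $O(L)$ bits and lists have length at most $\ell$. Initially $\ell=O(L^3)$.

The set of pairs (key, entry) is a feature map, so the receiver can learn it for $X$. For each key, rename every entry by its rank among the distinct entries that this key has in $X$, or by $0$ if it is not among them. Renaming does not increase edit distances. The lists are now strings over $\{0,\dots,\ell\}$.

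If $\ell\le L^{2/3}$, a whole list of $X$ has $O(L)$ bits. The set of pairs (key, nonempty list) is a feature map, and the receiver learns it.

Otherwise apply Lemma~\ref{lem:cuts} with $b=g$ to each list, and replace the list by its sequence of tiles. Encode each tile by its length and its shortest period as a string. By (a) and (b), one list edit changes $O(1)$ consecutive tiles. By (c), each tile in a list of $X$ has $O(g\log^2L)=O(L)$ bits. By (b), the new lists of $X$ have length $O(\ell/g)$. They determine the old lists, and we repeat the argument with them. After $O(1)$ repetitions $\ell\le L^{2/3}$.
\end{proof}

\begin{lemma}\label{lem:guess}
With $O(kL)$ further bits, the receiver can compute a string $\hat F\in\{0,1\}^n$ that agrees with $F$ on all but $O(k)$ segments.
\end{lemma}
\begin{proof}
Let $\Phi(S)$ consist of the pairs $(Z,t)$ such that $t\ge1$ and at least $t$ segments of $S$ equal $Z$. This is a feature map. Let $Y$ be the string that Lemma~\ref{lem:align} provides for $X$. For each segment of $X$, guess the most common segment of $Y$ with the same fingerprint. If there is none, or if its length is wrong, fill in zeros.

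Suppose a string $Z$ appears $\mu$ times as a segment of $X$ and $\mu'$ times as a segment of $Y$, and is guessed wrongly. Then either $\mu'=0$, or another string with the same fingerprint appears at least $\mu'$ times in $Y$. That other string does not occur in $X$. In both cases, strings with this fingerprint contribute at least $\mu$ elements to $\Phi(X)\sd\Phi(Y)$. Summing over fingerprints and blocks gives the claim.
\end{proof}

\subsection{Refining a Partition by a Factor $\sqrt L$}\label{sec:splitting}

We now generalize one level of the protocols in~\cite{haeupler,cjlw} from branching $2$ to branching $g$, at the same cost. From those papers we take the use of monotone self-matchings and the derandomization through short witnesses. Our hashes have only $O(g)$ bits, so we add a second, locally chosen hash that excludes collisions at small shifts.

\begin{lemma}\label{lem:split}
Suppose both parties know a partition of $[0,n)$ into intervals called \emph{groups}, and a partition of each group into at most $g$ intervals called \emph{pieces}. Suppose all pieces have length between $2L$ and $M$, and the receiver has a guess for $F$ that is wrong on $O(k)$ groups. With $O(kL)$ further bits it can compute a guess that is wrong on $O(k)$ pieces.
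\end{lemma}
\begin{proof}
Extend $F$ by zeros in both directions. For a group $Z$, let $Z^+$ be $Z$ extended by $2L$ on each side. Let $o=C_1g$ for a constant $C_1$ fixed below.

\emph{The hashes.} The \emph{local hash} of $Z$ is a function
\[
S\mapsto((\alpha S+\beta)\bmod p)\bmod2^o,
\]
where $S$ is read as an integer. We require it to separate $F[P]$ from $F[P+d]$ for every piece $P\subseteq Z$ and every $|d|<2L$ for which these strings differ. There are at most $4gL<2^o$ such pairs. So some prime $p=M^{O(1)}$ separates all of them, and by universality some $\alpha,\beta<p$ work. We use the first suitable triple $(p,\alpha,\beta)$. It depends only on $F[Z^+]$.

The \emph{global hash} is the inner-product hash of~\cite{haeupler}. It uses a table $R\in\F_2^{n\times o}$ and maps a string $S$ proposed for piece $P$ to the product of $S$ with the rows of $R$ indexed by $P$. The table will have an $O(\log n)$-bit description, which is sent.

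The \emph{tag} of a group consists of its triple and of both hash values of each of its pieces. It has $O(L+go)=O(L)$ bits. Since $Z^+$ is covered by $Z$ and its neighbors, the receiver's guess yields all but $O(k)$ tags correctly. By Lemma~\ref{lem:hamming} it can learn all tags.

\emph{Matchings.} A \emph{matching} into a string $S$ assigns shifts $d_P$ to some of the pieces. The windows $P+d_P$ must lie in $S$, be disjoint and be in order. Each $S[P+d_P]$ must have the same two hash values as $F[P]$. A matched piece is \emph{false} if $S[P+d_P]\ne F[P]$. The \emph{cost} is the number of unmatched pieces plus the total variation of the sequence of shifts, starting from $0$.

The pieces untouched by edits give a matching into $F'$ of cost at most $2k$. The receiver finds a cheapest matching into $F'$ by dynamic programming and copies the windows into its new guess. At most $k$ of these windows are touched by an edit. Discard them and move the others to their origins in $F$. This gives a matching into $F$ of cost at most $4k$.

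It therefore suffices to find $R$ such that every matching into $F$ of cost at most $4k$ has $O(k)$ false pieces. For given $R$ the sender can compute the largest number of false pieces by dynamic programming. So we only need to show that a good $R$ exists in an explicit space of polynomial size.

\emph{Coarse shifts.} Fix a matching into $F$ of cost at most $4k$. Scan the pieces while maintaining a number $D$, initially $0$. At each matched piece, as long as $|d_P-D|\ge L$, move $D$ by $L$ towards $d_P$. There are at most $4k/L$ moves. Let $D_Z$ be the value of $D$ on entering group $Z$. Call $Z$ \emph{steady} if no move occurs in it. Groups that are not steady contain at most $4kg/L\le4k$ pieces.

Call $Z$ \emph{safe} if $F[Z^++d]=F[Z^+]$ for some $d$ with $|d-D_Z|<L$. A steady safe group has no false piece. Indeed, for a matched piece we have $|d_P-d|<2L$ and $F[P+d_P]=F[P+d_P-d]$, so the local hash applies. If there are no moves at all, every group is steady and safe, and we are done. So assume $L\le4k$. Then $\log n=O(k)$.

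Let $f$ be the number of steady groups with a false piece, and let $x=\lceil(\log n)/g\rceil$. If $f<\max\{x,k/g\}$, there are $O(k)$ false pieces. We show that otherwise $R$ satisfies one of few unlikely conditions.

\emph{Witnesses.} At most $4k+f$ groups contain an unmatched piece, a change of shift or a false piece. A group that is not one of these, not adjacent to one, and neither first nor last, is safe. So at most $3(4k+f)+2\le17gf$ groups are unsafe.

Form $\lfloor f/x\rfloor\ge f/2x$ disjoint ranges of consecutive groups, each containing exactly $x$ steady groups with a false piece. By Markov's inequality, one of these ranges has
\begin{itemize}
\item at most $136gx$ unsafe groups,
\item at most $32gx/L$ moves, and
\item at most $16gxm$ groups.
\end{itemize}
A \emph{witness} consists of a range, an initial value of $D$ and a set of moves that obey these three bounds. In addition it specifies $x$ unsafe groups $Z$, and in each of them a piece $P$ and a shift $d$ with $|d-D_Z|<L$ and $F[P+d]\ne F[P]$. The witness \emph{occurs} if all $x$ of these pairs collide under the global hash. We have shown that some witness occurs.

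The set of witnesses does not depend on $R$. There are $n^{O(1)}=2^{O(gx)}$ choices for the range and the initial value. Let $y=\lfloor32gx/L\rfloor$. The moves form a multiset of at most $y$ pairs (group, direction), so they can be chosen in at most
\[
\binom{32gxm+y}{y}\le(O(mL))^y=2^{O(gx)}
\]
ways. These choices determine every $D_Z$ in the range, and hence which groups are unsafe. At most $2^{136gx}(2gL)^x$ choices remain. So there are at most $2^{C_0gx}$ witnesses, where $C_0$ does not depend on $C_1$.

A witness occurs exactly when $ox$ nonzero linear forms in disjoint sets of bits of $R$ vanish. If $R$ is $2^{-ox}$-biased, this has probability at most $2\cdot2^{-ox}$. With $C_1=C_0+2$, some $R$ avoids all witnesses. Explicit $\epsilon$-biased spaces on $t$ bits have size $(t/\epsilon)^{O(1)}$~\cite{nn}. Here this is $n^{O(1)}$, because $ox=O(\log n)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

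\begin{proof}
By Lemmas~\ref{lem:dictionary} to~\ref{lem:guess}, the receiver obtains all dictionaries, the partition $\mathcal Q_0$ of $F$ into nonempty segments, and a guess that is wrong on $O(k)$ of them.

Let $\mathcal Q_5$ arise by replacing each segment by its standard partition. By Lemma~\ref{lem:recipes}, each part of $\mathcal Q_5$ has a recipe over the dictionary of its block. Since $W\le g^5$, there are canonical intermediate partitions $\mathcal Q_1,\dots,\mathcal Q_4$ such that each step splits every part into at most $g$ parts.

Let $\mathcal P_t$ arise from $\mathcal Q_t$ by rounding all cuts down to multiples of $2L$ and merging coinciding cuts. Block boundaries do not move, so all parts have length between $2L$ and $M$. Each part of $\mathcal P_t$ consists of at most $g$ parts of $\mathcal P_{t+1}$. Each segment meets at most two parts of $\mathcal P_0$. So five applications of Lemma~\ref{lem:split} give a guess that is wrong on $O(k)$ parts of $\mathcal P_5$.

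Each part of $\mathcal P_5$ consists of fewer than $2L$ letters followed by a prefix of a part of $\mathcal Q_5$. It therefore has a recipe over the dictionary of its block. Assign to each part the lexicographically first recipe that produces its content. This recipe depends only on the content and the dictionary, and it can be found by trying all $2^{O(L)}=n^{O(1)}$ recipes.

The receiver does the same with its guess and obtains all but $O(k)$ recipes correctly. By Lemma~\ref{lem:hamming} it can learn all of them, and so it recovers $F$. In total we used $O(1)$ messages of $O(kL)=O(k\log\frac nk)$ bits, each computed from $F$ alone.
\end{proof}

\section{Locating the Blocks: The Proof of Lemma~\ref{lem:align}}\label{sec:align}

It remains to prove the first claim of Lemma~\ref{lem:align} for $N>1$. The receiver does not know where the blocks lie in $F'$, and far-away regions may look almost right. It improves a tentative choice of locations in $L+1$ rounds. Each round uses only $O(k)$ parity bits and halves a bound on the error. The update rule is in the spirit of expander decoding~\cite{ss} and of model-based sparse recovery~\cite{bcdh}.

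Constant-degree spectral expanders can be constructed in polynomial time on any large number of vertices~\cite{alon}. By taking powers we get, for an absolute constant $a_0$, regular multigraphs of degree $\Delta\le m^{a_0}$ whose random walk matrix has all nontrivial eigenvalues at most $m^{-2}$ in absolute value. We fix $a=2a_0+3$. Since $N>1$, we have $m^a\le M\le n^{0.004}$ and $k\ge n^{0.9}$.

\subsection{Candidates and Shadows}

Combine the blocks into $K=n/U$ \emph{units} of $u$ consecutive blocks each, where $U=uM$. A \emph{candidate} is a sequence of $u$ consecutive, possibly empty, intervals of a string. A \emph{sender candidate} lies in $F$ and has total length at most $3U$. A \emph{receiver candidate} lies in $F'$ and has total length at most $2U$. There are at most $(2n+1)\binom{3U+u}{u}\le n^4$ candidates of each kind.

For unit $i$ and a candidate $y$, apply the feature maps of the unit's $u$ blocks to the $u$ intervals of $y$. Let $\Psi_i(y)$ be the disjoint union of the results. Let $\Psi_i^*$ be the corresponding set for the true blocks, and put
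\[
E_i(y)=\Psi_i(y)\sd\Psi_i^*.
\]
Then $|E_i(y)|\le4\lambda U\le n^{0.01}$.

A \emph{selection} is a sequence $(y_1,\dots,y_K)$ of receiver candidates that lie in $F'$ in order and without overlap. Let $\kappa=2\lambda k$. Our goal is a selection with $\sum_i|E_i(y_i)|=O(\kappa)$.

Fix an optimal edit script. It maps the positions of $F$ and $F'$ monotonically to each other. Map each unit to $F'$, and use an empty candidate instead if the image is longer than $2U$. The latter happens only if more than $U$ edits fall on the unit. This gives a selection $y^*$ with
\begin{equation}\label{eq:true}
\textstyle\sum_i|E_i(y_i^*)|\le\kappa.
\end{equation}

Conversely, map each $y_i$ of an arbitrary selection to $F$, and use an empty candidate if the image is longer than $3U$. Again this happens only if more than $U$ edits fall on it. We call the resulting sender candidate $\bar y_i$ the \emph{shadow} of $y_i$. Each edit is charged to at most one $y_i$, so
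\begin{equation}\label{eq:shadow}
\textstyle\sum_i|E_i(y_i)\sd E_i(\bar y_i)|\le\kappa.
\end{equation}
The sender can examine all possible shadows without knowing $F'$.

\subsection{The Parity Checks}

Let $H$ be the walk matrix of an expander as above on the $K$ units. Attach $B=\lceil10^5\kappa/K\rceil$ \emph{checks} to each vertex, for a total of $Q=KB=O(k)$. Since $n\le2km$, we have $|E_i(y)|\le mB$. Since $K\ge m^2$, all entries of $H$ are at most $2m^{-2}$.

Fix a sampling rate $\gamma\in\{2^{-L},\dots,\frac12,1\}$. We will route each feature of unit $i$ to at most one check. For a set $E$ of features, $A_i(E)$ denotes the set of checks that receive an odd number of its elements. Thus $A_i$ commutes with $\sd$, and $|A_i(E)|\le|E|$.

\begin{lemma}\label{lem:checks}
The sender can efficiently find a routing, described by $O(k)$ bits, with the following property. Let $(x_i)$ and $(x_i')$ be any two sequences of sender candidates. Put $e_i=A_i(E_i(x_i))$, $w_i=\gamma|E_i(x_i)|$ and $w=\sum_iw_i$, and define $e_i',w_i',w'$ in the same way. Then
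\begin{align}
\textstyle\sum_i|e_i|&\ge w/4-\kappa,\label{eq:large}\\
\textstyle\sum_{i\ne j}|e_i\cap e'_j|&\le4ww'/Q+2\kappa.\label{eq:overlap}
\end{align}
\end{lemma}
\begin{proof}
\emph{Shortening the features.} Reduce all features modulo a prime $p$ with $n\le p\le n^{O(1)}$ that separates the features of all sender candidates. Apply a polynomial of degree less than $200$ over $\F_p$, and reduce the result modulo $\lceil n^{0.1}\rceil$.

For a random polynomial, a given set $E=E_i(x)$ contains $100$ disjoint colliding pairs with probability at most $n^{-8}$. There are at most $n^5$ such sets, so the sender can find a polynomial for which this never happens. Then the set $\tilde E$ of values taken an odd number of times on $E$ satisfies $|E|-200\le|\tilde E|\le|E|$.

\emph{The table.} Color the units with $\Delta^2+1$ colors so that distinct units with a common neighbor have different colors. The routing is a table with one entry for each pair of a color and a value. A random entry discards the value with probability $1-\gamma$. Otherwise it names a uniformly random one of the $\Delta$ edges at a unit, and a uniformly random check at the other end of that edge. The table has $O(\Delta^2n^{0.1}\log n)=O(k)$ bits.

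We fix the entries one at a time, in order of color, by the method of pessimistic estimators~\cite{raghavan}. A \emph{test} is a sum $Z=\sum_tZ_t$, where $Z_t\in\{0,1\}$ is efficiently computable from the first $t$ entries. Let $\mu_t$ be the expectation of $Z_t$ given the earlier entries, and let $\mu=\sum_t\mu_t$. The partial products of
\[
\prod_t\frac{2^{Z_t}}{1+\mu_t}\qquad\text{and}\qquad\prod_t\frac{2^{-Z_t}}{1-\mu_t/2}
\]
are martingales. For $n^{O(1)}$ tests we can choose each entry so that the sum of all these products does not increase. At the end every test satisfies $\mu/2-\tau\le Z\le2\mu+\tau$, where $\tau=O(\log n)$. We enlarge $\tau$ by a constant to absorb the difference between $|\tilde E|$ and $|E|$.

\emph{The tests.} For each unit $i$ and sender candidate $x_i$, we count the values in $\tilde E$ that
\begin{enumerate}
\item are not discarded. There are at least $w_i/2-\tau$ of these.
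\item go to a check already hit by an earlier value in $\tilde E$. At most $mB$ checks are hit, so $\mu\le w_i\cdot mB\cdot2m^{-2}/B$. There are at most $4w_i/m+\tau$ of these.
\item go to a given vertex $v$. There are at most $2w_iH_{iv}+\tau$ of these.
\item go into $e'_j$, for a given candidate $x_j'$ of a unit $j$ with an earlier color.
\end{enumerate}
The first two counts give $|e_i|\ge w_i/4-3\tau$. For the fourth count, the third one applied to $x'_j$ gives
\[
\mu\le\sum_v\frac{w_iH_{iv}(2w_j'H_{jv}+\tau)}{B}\le\frac{2w_iw_j'(H^2)_{ij}}B+m\tau.
\]
Hence, whenever $i\ne j$ have a common neighbor,
\[
|e_i\cap e_j'|\le4w_iw_j'(H^2)_{ij}/B+3m\tau.
\]
This bound is symmetric, so the order of the two colors does not matter. Without a common neighbor the intersection is empty.

\emph{Summing up.} We have $u=\Omega(\log n/L)$ and $M\ge\Delta^2m^3$. So the additive terms total at most
\[
3m\tau K\Delta^2=O(km^2\Delta^2L/M)\le\kappa.
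\]
This proves~\eqref{eq:large}. Since $w_i,w'_j\le mB$, the eigenvalue bound gives
\[
\textstyle\sum_{i,j}w_iw_j'(H^2)_{ij}\le ww'/K+m^{-4}K(mB)^2.
\]
After multiplication by $4/B$, the last term is $4Q/m^2\le\kappa$. This proves~\eqref{eq:overlap}.
\end{proof}

\subsection{Improving a Selection}

For each rate $\gamma$ the summary contains the routing and the symmetric difference of the sets $A_i(\Psi_i^*)$ over all units. This takes $O(k)$ bits per rate and $O(kL)$ bits in total. The \emph{weight} of a selection $y$ at rate $\gamma$ is $\gamma\sum_i|E_i(\bar y_i)|$.

\begin{lemma}\label{lem:improve}
From a selection of weight at most $208\kappa$ at rate $\gamma$, the receiver can efficiently compute a selection of weight at most $104\kappa$ at rate $\gamma$.
\end{lemma}
\begin{proof}
Let $y$ be the given selection and put $f_i=A_i(E_i(y_i))$. Let $z$ be the symmetric difference of all $f_i$, and let $z_i=z\sd f_i$. The receiver can compute $z$ from the summary and the sets $\Psi_i(y_i)$. For any candidate $y_i'$ put $f_i'=A_i(E_i(y_i'))$. The receiver can also compute
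\[
z_i\sd f_i'=z\sd A_i\big(\Psi_i(y_i)\sd\Psi_i(y_i')\big).
\]
By dynamic programming it finds a selection $y'$ that minimizes $\sum_i|z_i\sd f_i'|$.

Define $e_i,w$ and $e_i',w'$ as in Lemma~\ref{lem:checks} for the shadows of $y$ and of $y'$. By~\eqref{eq:true}, the minimum is at most $\sum_i|z_i|+\kappa$. By~\eqref{eq:shadow}, replacing $f'_i$ by $e'_i$ changes it by at most $\kappa$. Therefore
\begin{equation}\label{eq:opt}
\textstyle\sum_i|e_i'|\le2\sum_i|e_i'\cap z_i|+2\kappa.
\end{equation}

Let $T=\bigcup_j(f_j\sd e_j)$. Then $|T|\le\kappa$ by~\eqref{eq:shadow}, and $z_i\subseteq T\cup\bigcup_{j\ne i}e_j$. Let $\nu_t$ be the number of sets $e_i'$ that contain check $t$. Applying~\eqref{eq:overlap} to two copies of the shadow of $y'$ gives $\sum_t\nu_t(\nu_t-1)\le4w'^2/Q+2\kappa$. Since $\nu_t\le1+\sqrt{\nu_t(\nu_t-1)}$, the Cauchy--Schwarz inequality yields
\[
\textstyle\sum_i|e_i'\cap T|=\sum_{t\in T}\nu_t\le3\kappa+2w'\sqrt{\kappa/Q}.
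\]
Combining this with~\eqref{eq:large}, \eqref{eq:overlap} and~\eqref{eq:opt}, we get
\[
\frac{w'}4\le13\kappa+w'\Big(\frac{8w}Q+4\sqrt{\frac\kappa Q}\Big).
\]
As $w\le208\kappa$ and $Q\ge10^5\kappa$, the bracket is below $\frac18$. So $w'\le104\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:align}]
Begin with the selection in which all candidates are empty. At rate $2^{-L}\le1/m$ its weight is at most $\lambda n/m\le\kappa$. Alternately apply Lemma~\ref{lem:improve} and double the rate. After the round with $\gamma=1$ we have $\sum_i|E_i(\bar y_i)|\le104\kappa$. By~\eqref{eq:shadow}, $\sum_i|E_i(y_i)|\le105\kappa$. The contents of the selected intervals are the required strings $Y_1,\dots,Y_N$.
\end{proof}

\section{New Error Correcting Codes and the Proof of Theorem~\ref{thm:codes}}

We use the folklore reduction from codes to document exchange, as in~\cite{haeupler,cjlw}.

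\begin{proof}[Proof of Theorem~\ref{thm:codes}]
Let $S_X$ be the summary of the message $X$ for $2k$ edits, or $X$ itself if $2k>n/2$. Schulman and Zuckerman~\cite{sz} give binary codes of constant rate that correct a constant fraction of edits with polynomial-time encoding and decoding. Pad $S_X$ to a fixed length $O(k\log\frac nk)$ that is large enough for its encoding $E(S_X)$ to tolerate $2k$ edits. The codeword is $X$ followed by $E(S_X)$.

Split the received string after its $n$-th letter. The two parts are within distance $2k$ of $X$ and of $E(S_X)$, respectively. Decode the second part to obtain $S_X$, and then recover $X$ by Theorem~\ref{thm:main}.

For the claim about rates take $k=\lceil2\delta n\rceil$. For small $\delta$ and large $n$ the redundancy is $O(\delta\log\frac1\delta)\,n\le n$. So $k$ is at least a $\delta$ fraction of the codeword length.
\end{proof}

The order of the summary size and of the redundancy is now determined for all $k$. It remains open whether the same size can be achieved deterministically in near-linear time, and what the best leading constant is.

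\end{document}
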